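\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}

\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cI{\mathcal{I}}
\def\cJ{\mathcal{J}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\hX{\widehat{X}}
\def\cExt{\mathcal{E}xt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\length}{length}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{coro}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[lem]{Remark}

\begin{document}
\title[Connectedness and ample normal bundles]{Connectedness of intersections of subvarieties with ample normal bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the connectedness problem of Fulton and Hansen in an arbitrary smooth complex projective variety $X$. We prove that two subvarieties with ample normal bundles have connected intersection when their dimensions add up to more than $\dim X$. We also count the connected components of the inverse image of one such subvariety under any morphism whose image has large enough dimension and meets a fixed open subset of $X$.
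\end{abstract}

\section{Introduction}

This paper is about the connectedness of intersections in a smooth projective variety. Varieties are irreducible and defined over $\mathbb C$, and connected sets are non-empty.

Let $X$ be a smooth projective variety and write $n=\dim X$. If $Y\subset X$ is a closed subvariety which is a local complete intersection (lci for short) with ideal sheaf $\cI$, its normal bundle is $N_Y=(\cI/\cI^2)^*$. Every smooth subvariety of $\mathbb P^n$ has ample normal bundle. Since the work of Hartshorne \cite{H1,H2}, one asks which properties of subvarieties of $\mathbb P^n$ follow from the ampleness of $N_Y$ alone.

One of the most useful of these properties was found by Fulton and Hansen in \cite{FH}.

\begin{theo}\label{FH}
Let $Y\subset\mathbb P^n$ be a closed subvariety and let $f:V\to\mathbb P^n$ be a morphism from a projective variety. If $\dim f(V)+\dim Y>n$, then $f^{-1}(Y)$ is connected.
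\end{theo}

Fulton and Hansen conjectured that connectedness persists in other ambient varieties under an ampleness assumption on normal bundles (see \cite{FH} and the open questions in \cite{FL}). If only $N_Y$ is assumed to be ample, this fails by an example of Hartshorne, in which $Y$ lifts to a nontrivial cover of $X$ (see \cite{Bad,Hal} and Subsection 5.3). What remains is the case of two subvarieties which both have ample normal bundle. It is the connectedness counterpart of Hartshorne's conjecture that such subvarieties meet (\cite[Chapter III, Section 4]{H2}).

The known extensions of Theorem \ref{FH} use global assumptions. Faltings \cite{Fal}, Hansen \cite{Han} and Debarre \cite{Deb} treat homogeneous ambient varieties, and Halic \cite{Hal} assumes a bound on the cohomological dimension of $X\setminus Y$. When $N_Y$ is ample and $X$ is arbitrary, one has finiteness statements. The field of formal rational functions along $Y$ is finite over $\mathbb C(X)$ by \cite{H1}, and for smooth $Y$ the image of $\pi_1(Y)$ has finite index in $\pi_1(X)$ by \cite{NR}.

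Our main result settles the problem with no further assumption on $X$.

\begin{theo}\label{main}
Let $X$ be a smooth projective variety and let $Y,Z\subset X$ be lci subvarieties with ample normal bundles. If $\dim Y+\dim Z>\dim X$, then $Y\cap Z$ is connected.
\end{theo}

We deduce it from the following theorem. Part (3) says that, away from a proper closed subset, a cover as in Hartshorne's example is the only obstruction to Theorem \ref{FH}.

\begin{theo}\label{general}
Let $Y\subsetneq X$ be an lci subvariety of dimension $a\geq1$ with ample normal bundle. There exist a dense open subset $U\subset X$ and a connected finite \'etale cover $U'\to U$, of degree $d$, with the following properties.
\begin{itemize}
\item[(1)] If $2a\geq n$, then $d=1$.
\item[(2)] If $Z\subset X$ is an lci subvariety with nef normal bundle and $\dim Z+a>n$, then $Y\cap Z$ has at least one and at most $d$ connected components.
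\item[(3)] Let $f:V\to X$ be a morphism from a normal projective variety such that $f(V)$ meets $U$ and $\dim f(V)+a>n$. Then $f^{-1}(Y)$ and $V\times_XU'$ have the same number of connected components.
\end{itemize}
\end{theo}

Note that in (2) the subvariety $Z$ need not meet $U$. By (1) and (3), when $2a\geq n$ the conclusion of Theorem \ref{FH} holds for every morphism whose image meets $U$.

The proof compares the sections of a sheaf on $X$ with its formal sections along $Y$. We resolve a dual sheaf by sums of line bundles, with twists controlled by its regularity. The two spaces of sections then agree up to a power of a fixed form $g$, and the exponent depends only on the regularity. When $N_Z$ is nef, the duals of all the infinitesimal neighborhoods of $Z$ have a common bound on their regularity. On a very thick neighborhood, a fixed power of $g$ does no harm.

\section{Formal neighborhoods}

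We fix $Y\subsetneq X$ as in Theorem \ref{general} and denote by $\hX$ the formal completion of $X$ along $Y$. For a coherent sheaf $\cG$ on $X$, we write $H^i(\hX,\cG)$ for the cohomology of its completion. We also fix a very ample line bundle $\cO_X(1)$ such that
\begin{equation}\label{acyclic}
H^i(X,\cO_X(m))=0\quad\text{for all } i>0,\ m>0.
\end{equation}
Put $\Gamma_*(X,\cG)=\bigoplus_{m\geq0}H^0(X,\cG(m))$ and define $\Gamma_*(\hX,\cG)$ in the same way. Let $R=\Gamma_*(X,\cO_X)$. In this section we study the graded $R$-modules
$$A^i=\bigoplus_{m\geq0}H^i(\hX,\cO_X(m)),\qquad 0\leq i<a.$$

\subsection{A finiteness theorem}

We will use Fujita's vanishing theorem (\cite[Theorem 1.4.35]{Laz}). Given a coherent sheaf $\cF$ and an ample line bundle $H$ on a projective scheme, there is $k_0$ such that $\cF\otimes H^{\otimes k_0}\otimes D$ has no higher cohomology for every nef line bundle $D$. The next estimate goes back to Hartshorne \cite{H1}.

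\begin{lem}\label{growth}
There is a constant $C$ such that $\dim A^i_m\leq C(m+1)^n$ for all $i<a$ and $m\geq0$.
\end{lem}

\begin{proof}
By the Mittag-Leffler condition, $A^i_m=\varprojlim_kH^i(X,(\cO_X/\cI^k)(m))$. Hence
$$\dim A^i_m\leq\sum_{k\geq0}h^i(Y,S^kN_Y^*(m)).$$
Let $p:P=\mathbb P(N_Y)\to Y$ be the projective bundle of quotients, which has dimension $n-1$. Serre duality on the Gorenstein variety $Y$ gives
$$h^i(Y,S^kN_Y^*(m))=h^{a-i}\big(P,\cO_P(k)\otimes p^*\omega_Y(-m)\big).$$
Since $\cO_P(1)$ is ample, $\cO_P(e)\otimes p^*\cO_Y(-1)$ is nef for some $e>0$. By Fujita's theorem, the right-hand side vanishes for $k\geq k_0+em$. For smaller $k$ it is $O((m+1)^{n-1})$, by the usual bound for the cohomology of products of powers of two line bundles on a projective scheme of dimension $n-1$. The lemma follows by summing over $k$.
\end{proof}

\subsection{Modules with derivations}

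The modules $A^i$ need not be finitely generated. We show that they become so after inverting one form. The argument is an adaptation of Bernstein's proof that modules of minimal growth over the Weyl algebra have finite length \cite{Ber}. For $X=\mathbb P^n$, the differential structure of formal cohomology was exploited by Ogus \cite{Og}.

Fix a nonzero $x\in R_1$. The ring $R_x$ is smooth over $\mathbb C$. Choose homogeneous derivations $\theta_1,\ldots,\theta_\nu$ of $R$ which generate $\Der(R_x)$. After multiplying them by powers of $x$, we may assume that they all have the same degree $\delta\geq1$.

A derivation $\theta$ of $R$ of degree $e\geq0$ gives $\mathbb C$-linear maps of sheaves $\cO_X(m)\to\cO_X(m+e)$ which send $\cI^{k+1}(m)$ into $\cI^k(m+e)$. So $\theta$ acts on the completions, and therefore on $A^i$. This action is $R$-linear in $\theta$, respects brackets, and satisfies the Leibniz rule
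\begin{equation}\label{leibniz}
\theta(ru)=\theta(r)u+r\theta(u)\quad\text{for } r\in R.
\end{equation}

\begin{lem}\label{bernstein}
Let $E\neq0$ be a graded $R$-module without $x$-torsion, on which the $\theta_j$ act by operators of degree $\delta$ satisfying \eqref{leibniz}. Then
$$\liminf_{m\to\infty}\frac{\dim E_m}{m^n}\geq\frac1{\delta^nn!}.$$
\end{lem}

\begin{proof}
Choose $\xi\in E_{m_0}$ whose annihilator is a prime ideal $\mathfrak p$, and let $h$ be the height of $\mathfrak p$. Then $x\notin\mathfrak p$, so $R_{\mathfrak p}$ is regular and $h\leq n$. In characteristic $0$, the $\theta_j$ span the dual of $\mathfrak pR_{\mathfrak p}/\mathfrak p^2R_{\mathfrak p}$. We may assume that $\theta_1,\ldots,\theta_h$ give a basis of it.

Let $D_1,\ldots,D_j$ be taken among these operators. By \eqref{leibniz} and induction on $j$, the element $D_1\cdots D_j\xi$ is killed by $\mathfrak p^{j+1}$, and for $t_1,\ldots,t_j\in\mathfrak p$ we have
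\begin{equation}\label{pairing}
t_1\cdots t_j\,D_1\cdots D_j\xi=(-1)^j\sum_{\sigma\in\mathfrak S_j}D_1(t_{\sigma(1)})\cdots D_j(t_{\sigma(j)})\,\xi.
\end{equation}
Write $\theta^\alpha=\theta_1^{\alpha_1}\cdots\theta_h^{\alpha_h}$. Suppose that $\sum_{|\alpha|\leq j}r_\alpha\theta^\alpha\xi=0$ with $r_\alpha\in R$, and multiply this relation by all products $t_1\cdots t_j$. The sum in \eqref{pairing} is the natural pairing between the $j$-th symmetric powers of $\mathfrak pR_{\mathfrak p}/\mathfrak p^2R_{\mathfrak p}$ and of its dual, and this pairing is perfect. Hence $r_\alpha\in\mathfrak p$ whenever $|\alpha|=j$. It follows that
$$\dim E_m\geq\sum_{\alpha\in\mathbb N^h}\dim(R/\mathfrak p)_{m-m_0-\delta|\alpha|}.$$
The ring $R/\mathfrak p$ contains a polynomial ring on $n-h+1$ linear forms. So the sum is at least the number of $(\alpha,\beta)\in\mathbb N^h\times\mathbb N^{n-h}$ with $\delta(|\alpha|+|\beta|)\leq m-m_0$, which is asymptotic to $m^n/(\delta^nn!)$.
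\end{proof}

\begin{prop}\label{free}
There exist a nonzero homogeneous $g\in R$ divisible by $x$ and, for each $i<a$, homogeneous elements $u_{i,1},\ldots,u_{i,d_i}\in A^i$ such that:
\begin{itemize}
\item[(1)] $u_{i,1},\ldots,u_{i,d_i}$ are linearly independent over $R$, and $u_{0,1}=1$;
\item[(2)] for every $m$ there is $N$ with $g^NA^i_m\subset\bigoplus_sRu_{i,s}$.
\end{itemize}
\end{prop}

\begin{proof}
We may treat each $i$ separately and multiply the resulting forms $g$. Let $M=A^i$. By Lemma \ref{growth}, $M$ has finite rank over $R$. Take for the $u_{i,s}$ a maximal independent family of homogeneous elements, starting with $1$ if $i=0$.

The operators $\theta_j$ extend to $M_x$. We claim that $M_x$ is finitely generated over the ring of operators generated by $R_x$ and the $\theta_j$. Otherwise, there is an infinite strictly increasing chain $M^{(1)}\subsetneq M^{(2)}\subsetneq\cdots$ of graded $R_x$-submodules which are stable under the $\theta_j$. Let $\Lambda$ be the image of $M$ in $M_x$. Lemma \ref{bernstein} applies to each of the modules
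$$(M^{(k+1)}\cap\Lambda)/(M^{(k)}\cap\Lambda).$$
Thus $\dim\Lambda_m/m^n$ tends to infinity, which contradicts Lemma \ref{growth}.

Let $F_0\subset M_x$ be the $R_x$-span of a finite set of homogeneous generators, and put $F_{k+1}=F_k+\sum_j\theta_jF_k$ and $F_{-1}=0$. Each $F_k$ is a finitely generated graded $R_x$-module. The brackets of the $\theta_j$ are $R_x$-linear combinations of the $\theta_j$. So $\bigoplus_kF_k/F_{k-1}$ is a finitely generated module over a polynomial ring in $\nu$ variables over $R_x$. By generic freeness (\cite[Theorem 14.4]{Eis}), it becomes free over $R_{x\gamma}$ for some nonzero $\gamma\in R$.

Since $M$ has finite rank, $F_k/F_{k-1}$ has rank $0$ for all large $k$. It is then killed by a power of $\gamma$, and hence by a power of the top homogeneous component $\gamma_0$ of $\gamma$. Therefore $M_{x\gamma_0}$ is a finitely generated $R_{x\gamma_0}$-module. Its quotient by the span of the $u_{i,s}$ is graded and torsion, so it is killed by a nonzero homogeneous $\gamma_1\in R$. Let $g=x\gamma_0\gamma_1$. Then (2) holds because $M_m$ is finite-dimensional.
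\end{proof}

\subsection{The cover attached to $Y$}

We recall a standard fact on formal functions (compare \cite{Bad}).

\begin{lem}\label{domain}
Let $\widehat V$ be the completion of a normal variety $V$ along a connected closed subset $W$, and let $L$ be a line bundle on $V$. Then $\bigoplus_{m\geq0}H^0(\widehat V,L^{\otimes m})$ is a domain containing $\bigoplus_{m\geq0}H^0(V,L^{\otimes m})$.
\end{lem}

\begin{proof}
Consider the affine open sets $\Spec D$ on which $L$ is trivial and whose intersection with $W$ is connected. They give a basis for the topology of $W$. The completion $\widehat D$ is normal because $D$ is normal and excellent, and its spectrum is connected. So it is a domain. The map $D\to\widehat D$ and the restriction maps between such completions are flat, hence injective. As $W$ is connected, a nonzero formal section is nonzero on each of these open sets. The lemma follows.
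\end{proof}

We write $d=d_0$ and $u_s=u_{0,s}$. By Proposition \ref{free} and Lemma \ref{domain}, $A^0_g$ is a domain and is a free $R_g$-module with basis $u_1,\ldots,u_d$. Both rings contain the unit $x$ of degree $1$. Taking degree $0$ parts, we get a finite flat morphism of degree $d$ between varieties
$$U':=\Spec(A^0_g)_0\longrightarrow U:=\Spec(R_g)_0=\{g\neq0\}\subset X.$$
Proposition \ref{free} remains true when $g$ is replaced by a nonzero homogeneous multiple. So we may assume that $U'\to U$ is \'etale. This is the cover of Theorem \ref{general}, and $g$ is fixed from now on.

\section{Resolutions}

\subsection{Kernel sheaves}

Recall that a coherent sheaf $\cF$ is $r$-regular if $H^i(X,\cF(r-i))=0$ for all $i>0$. By Mumford's theorem (\cite[Theorem 1.8.5]{Laz}), $\cF$ is then $(r+1)$-regular, $\cF(r)$ is globally generated, and the maps $H^0(\cF(r))\otimes R_m\to H^0(\cF(r+m))$ are surjective for $m\geq0$.

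If the support of $\cF$ has codimension $c$, we write $\cF^\dagger=\cExt^c(\cF,\cO_X)$. The following lemma is the dual form of a well-known consequence of regularity.

\begin{lem}\label{resolution}
Let $\cF$ be an $r$-regular sheaf whose support has codimension $c$. There is a complex
$$Q^\bullet:\quad0\to Q^{-c}\to Q^{-c+1}\to\cdots\to Q^0\to Q^1\to\cdots$$
which is exact in negative degrees and has cohomology sheaf $\cF^\dagger$ in degree $0$, such that $Q^j$ is a finite direct sum of copies of $\cO_X(t_j)$, where $t_j=r+(c+j)(n+1)$.
\end{lem}

\begin{proof}
Consider the evaluation sequence
$$0\to\cK\to H^0(\cF(r))\otimes\cO_X(-r)\to\cF\to0.$$
By \eqref{acyclic}, $H^i(\cO_X(n+1-i))=0$ for $i>0$. Hence $H^i(\cK(r+n+1-i))$ vanishes for $i=1$ by the surjectivity recalled above, and for $i\geq2$ by the regularity of $\cF$. Thus $\cK$ is $(r+n+1)$-regular.

Iterating, we obtain a resolution $P_\bullet\to\cF$ in which $P_k$ is a sum of copies of $\cO_X(-r-k(n+1))$. Put $Q^j=P_{c+j}^*$. The cohomology sheaves of $Q^\bullet$ are the sheaves $\cExt^{c+j}(\cF,\cO_X)$, which vanish for $j<0$.
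\end{proof}

The point is that the twists $t_j$ are bounded in terms of $r$. We have no control on the ranks of the $Q^j$, and we will not need any.

\subsection{A comparison theorem}

Fix $r\geq1$ and $c\geq0$, and let $\cF$ run through all $r$-regular sheaves whose support has codimension $c$. Suppose that a graded $R$-module $M(\cF)$ is given for each $\cF$. We say that this family is \emph{negligible} if for every $m$ there is $N$, independent of $\cF$, such that $g^NM(\cF)_m=0$. Submodules, quotients and extensions of negligible families are negligible.

Consider the map of graded $R$-modules
$$\Phi_\cF:\bigoplus_{s=1}^d\Gamma_*(X,\cF^\dagger)(-\deg u_s)\longrightarrow\Gamma_*(\hX,\cF^\dagger),\qquad(\sigma_s)_s\mapsto\sum_s\sigma_su_s.$$

\begin{prop}\label{crucial}
In the above setting:
\begin{itemize}
\item[(1)] if $c\leq a$, the kernels of the maps $\Phi_\cF$ form a negligible family;
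\item[(2)] if $c<a$, the cokernels of the maps $\Phi_\cF$ form a negligible family.
\end{itemize}
\end{prop}

\begin{proof}
Let $Q^\bullet$ be the complex of Lemma \ref{resolution}. Since $t_j\geq1$, the sheaves $Q^j(m)$ have no higher cohomology on $X$ for $m\geq0$. Therefore
\begin{equation}\label{global}
H^j(\Gamma_*(X,Q^\bullet))=0\ \text{ for } j<0,\qquad H^0(\Gamma_*(X,Q^\bullet))=\Gamma_*(X,\cF^\dagger).
\end{equation}
On $\hX$ we have the hypercohomology spectral sequence of graded $R$-modules
$$E_1^{j,i}=\bigoplus_{m\geq0}H^i(\hX,Q^j(m))\ \Longrightarrow\ \bigoplus_{m\geq0}\mathbb H^{i+j}(\hX,Q^\bullet(m)),$$
which lives in the region $j\geq-c$, $i\geq0$. Completion is exact on coherent sheaves. So the abutment in total degree $0$ is $\Gamma_*(\hX,\cF^\dagger)$.

Let $i<a$. Multiplication by the classes $u_{i,s}$ gives a map of complexes
\begin{equation}\label{subcomplex}
\bigoplus_{s=1}^{d_i}\Gamma_*(X,Q^\bullet)(-\deg u_{i,s})\longrightarrow E_1^{\bullet,i}.
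\end{equation}
It is injective by Proposition \ref{free}(1). We claim that each term of its cokernel is negligible. Indeed, the degree $m$ part of $E_1^{j,i}$ is a direct sum of copies of $A^i_{t_j+m}$. Choose $N$ such that
$$g^NA^i_{t_j+m}\subset\bigoplus_sRu_{i,s}\qquad\text{and}\qquad N\deg g\geq\deg u_{i,s}\ \text{ for all } s.$$
Then $g^N$ maps this degree $m$ part into the image of \eqref{subcomplex}, and $N$ does not depend on $\cF$.

By \eqref{global} and the long exact sequence of cohomology, we get two facts.
\begin{itemize}
\item[(a)] The family $E_2^{j,i}$ is negligible if $j<0$ and $i<a$.
\item[(b)] The map $\bigoplus_s\Gamma_*(X,\cF^\dagger)(-\deg u_s)\to E_2^{0,0}$ has negligible kernel and cokernel.
\end{itemize}
The map $\Phi_\cF$ is the composition of the map in (b) with the edge map
$$E_2^{0,0}\to\Gamma_*(\hX,\cF^\dagger).$$
The kernel of the edge map is filtered by the images of the differentials arriving at $E^{0,0}$. These are subquotients of $E_2^{-k,k-1}$ for $2\leq k\leq c$, so they are negligible by (a) when $c\leq a$. The cokernel of the edge map is filtered by the modules $E_\infty^{-k,k}$ for $1\leq k\leq c$. These are negligible by (a) when $c<a$.
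\end{proof}

\section{Thickenings}

\subsection{A uniform bound on regularity}

Let $Z\subset X$ be an lci subvariety of codimension $c$ with ideal sheaf $\cJ$, and let $\pi:Z'\to Z$ be a finite \'etale cover. For $l\geq1$, let $Z_l$ be the subscheme defined by $\cJ^l$. \'Etale covers extend uniquely over nilpotent thickenings, so $\pi$ extends to a finite \'etale cover $\pi_l:Z'_l\to Z_l$. We regard
$$\cG_l=\pi_{l*}\cO_{Z'_l}$$
as a sheaf on $X$. It is locally free over $\cO_{Z_l}$. Filtering such thickenings by symmetric powers of the conormal bundle is the usual way to use the positivity of $N_Z$ (see \cite{H1}, and \cite{Lau} for the nef case).

\begin{lem}\label{uniform}
Assume that $N_Z$ is nef. Then $\cG_l$ is Cohen--Macaulay of codimension $c$, and $(\cG_l^\dagger)^\dagger=\cG_l$. Moreover, there is $r\geq1$ such that $\cG_l^\dagger$ is $r$-regular for all $l$.
\end{lem}

\begin{proof}
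This is clear if $c=0$, so assume that $c>0$. The filtration of $\cG_l$ by the subsheaves $\cJ^k\cG_l$ has graded pieces $S^kN_Z^*\otimes\cG_1$ for $0\leq k<l$. For a vector bundle $E$ on $Z$, the sheaf $\cExt^j(E,\cO_X)$ vanishes for $j\neq c$ and equals $E^*\otimes\det N_Z$ for $j=c$. Hence $\cG_l$ is Cohen--Macaulay and biduality holds for it. Moreover, $\cG_l^\dagger$ has a filtration with graded pieces
$$S^kN_Z\otimes B,\qquad\text{where } B=\cG_1^*\otimes\det N_Z.$$
It suffices to bound the regularity of these sheaves independently of $k$.

Let $p:P=\mathbb P(N_Z)\to Z$. The line bundle $\cO_P(1)$ is nef and $\cO_P(1)\otimes p^*\cO_Z(1)$ is ample. By Fujita's theorem, there is $k_0$ such that
$$H^i(Z,S^kN_Z\otimes B(m))=H^i\big(P,\cO_P(k)\otimes p^*B(m)\big)=0$$
for $i>0$ and $k,m\geq k_0$. Serre vanishing takes care of the finitely many $k<k_0$.
\end{proof}

By Krull's intersection theorem, a fixed nonzero form does not vanish on $Z_l$ when $l$ is large. Since $\pi_l$ is faithfully flat, we have for every $N$
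\begin{equation}\label{krull}
g^N\neq0\ \text{ in }\Gamma_*(X,\cG_l)\quad\text{for } l\gg0.
\end{equation}

\subsection{Subvarieties of large dimension}

We first apply this to the thickenings of $Y$ itself, and prove Theorem \ref{general}(1).

\begin{prop}\label{degreeone}
If $2a\geq n$, then $d=1$.
\end{prop}

\begin{proof}
Take $Z'=Z=Y$, so that $\cG_l=\cO_X/\cI^l$ and $c=n-a\leq a$. The sheaf $\cG_l$ is its own completion along $Y$. Suppose that $d\geq2$. The formal section $u_2$ restricts to a section $v_l\in H^0(X,\cG_l(\deg u_2))$. Since $u_1=1$, the element
$$(v_l,-1,0,\ldots,0)$$
lies in the kernel of $\Phi_\cF$ for $\cF=\cG_l^\dagger$. Its degree is $\deg u_2$, which does not depend on $l$. By Lemma \ref{uniform} and Proposition \ref{crucial}(1), it is killed by $g^N$ for some $N$ independent of $l$. Looking at the second entry, we find that $g^N=0$ in $\Gamma_*(X,\cG_l)$ for all $l$. This contradicts \eqref{krull}.
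\end{proof}

\section{Connectedness theorems}

\subsection{Subvarieties with nef normal bundle}

Theorem \ref{general}(2) is the case $Z'=Z$ of the following statement.

\begin{theo}\label{nef}
Let $Z\subset X$ be an lci subvariety with nef normal bundle such that $\dim Z+a>n$. Let $\pi:Z'\to Z$ be a finite \'etale cover with $Z'$ irreducible. Then the number $q$ of connected components of $\pi^{-1}(Y\cap Z)$ satisfies $1\leq q\leq d$.
\end{theo}

\begin{proof}
We keep the notation of Subsection 4.1. We have $c<a$. By Lemma \ref{uniform}, both parts of Proposition \ref{crucial} apply to the sheaves $\cF=\cG_l^\dagger$, for which $\cF^\dagger=\cG_l$.

If $q=0$, the completion of $\cG_l$ along $Y$ is zero. Then $(1,0,\ldots,0)$ lies in the kernel of $\Phi_\cF$ for all $l$, and Proposition \ref{crucial}(1) contradicts \eqref{krull}. Thus $q\geq1$.

Let $W_1,\ldots,W_q$ be the connected components. The completion of $\cG_l$ is the direct image of the structure sheaf of the completion of $Z'_l$ along $W_1\sqcup\cdots\sqcup W_q$. Let $e_i\in H^0(\hX,\cG_l)$ be the idempotent which equals $1$ along $W_i$ and $0$ along the other components. By Proposition \ref{crucial}(2), there is $N$ independent of $l$ such that
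\begin{equation}\label{idempotent}
g^Ne_i=\sum_{s=1}^d\sigma_{is}u_s,\qquad\sigma_{is}\in H^0\big(X,\cG_l(N\deg g-\deg u_s)\big).
\end{equation}

Let $\eta$ be the generic point of $Z$, and trivialize $\cO_X(1)$ near $\eta$. The stalk $T_l=(\cG_l)_\eta$ is the local ring of $Z'_l$ at its generic point. Consider the $T_l$-linear map
$$\psi:T_l^q\to T_l^d,\qquad(b_i)_i\mapsto\Big(\sum_ib_i\sigma_{is}\Big)_s.$$
We claim that $g^N$ kills the kernel of $\psi$. Let $(b_i)_i$ be in this kernel. After multiplying by a form which does not vanish on $Z$, we may assume that the $b_i$ are global sections of some $\cG_l(m)$. The sections $\sum_ib_i\sigma_{is}$ vanish at $\eta$. So they vanish identically, because $\cG_l$ has no embedded points. By \eqref{idempotent}, we get $\sum_ig^Nb_ie_i=0$. This means that $g^Nb_i$ vanishes on the completion of $Z'_l$ along $W_i$, and hence on a Zariski neighborhood of $W_i$ in $Z'_l$. As $Z'$ is irreducible, $g^Nb_i=0$ in $T_l$. This proves the claim.

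We now compare lengths over $\cO_{X,\eta}$. The kernel of $\psi$ has length at least $(q-d)\length(T_l)$. The kernel and the cokernel of the multiplication by $g^N$ on $T_l$ have the same length. Hence the claim gives
\begin{equation}\label{lengths}
(q-d)\length(T_l)\leq q\length(T_l/g^NT_l).
\end{equation}
If $c=0$, the right-hand side is zero. Assume that $c>0$. The module $T_l$ is free of rank $\deg\pi$ over $\cO_{X,\eta}/\cJ^l_\eta$. The local ring $\cO_{X,\eta}$ is a domain of dimension $c$, and $N$ is fixed. So for large $l$, $\length(T_l)$ is a polynomial of degree $c$ in $l$, while $\length(T_l/g^NT_l)=O(l^{c-1})$. In both cases \eqref{lengths} forces $q\leq d$.
\end{proof}

\begin{coro}\label{connected}
Assume that $2a\geq n$. Let $Z\subset X$ be an lci subvariety with nef normal bundle such that $\dim Z+a>n$. Then $Y\cap Z$ is connected. If moreover $Z$ is normal, the map of \'etale fundamental groups $\pi_1(Y\cap Z)\to\pi_1(Z)$ is surjective.
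\end{coro}

\begin{proof}
By Proposition \ref{degreeone}, $d=1$. So $q=1$ in Theorem \ref{nef} for every irreducible finite \'etale cover of $Z$. The trivial cover gives the first assertion. If $Z$ is normal, every connected finite \'etale cover of $Z$ is irreducible. It therefore stays connected over $Y\cap Z$, and this is the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By symmetry, we may assume that $\dim Y\geq\dim Z$, so that $2\dim Y>n$. If $Y=X$, there is nothing to prove. Otherwise we apply Corollary \ref{connected}.
\end{proof}

\begin{rema}
The proof that $q\geq1$ uses only Proposition \ref{crucial}(1). So it also shows that $Y$ and $Z$ meet when $\dim Y+\dim Z=n$.
\end{rema}

\subsection{Arbitrary morphisms}

We now turn to the last part of Theorem \ref{general}. No thickening is needed here, because $g$ does not vanish on the image.

\begin{proof}[Proof of Theorem \ref{general}(3)]
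Let $V\to V_0\to X$ be the Stein factorization of $f$. The variety $V_0$ is normal, and $V\to V_0$ is proper and surjective with connected fibers. So replacing $V$ by $V_0$ changes neither of the two numbers, and we may assume that $f$ is finite.

Then $\cG=f_*\cO_V$ is pure of codimension $c=n-\dim V<a$ and satisfies Serre's condition $(S_2)$. For such a sheaf, $(\cG^\dagger)^\dagger=\cG$ (\cite[Proposition 1.1.10]{HL}). We apply Proposition \ref{crucial} to $\cF=\cG^\dagger$, with any $r\geq1$ for which it is $r$-regular. After inverting $g$, we find that the natural homomorphism of graded rings
\begin{equation}\label{rings}
\Gamma_*(X,\cG)_g\otimes_{R_g}A^0_g\longrightarrow\Gamma_*(\hX,\cG)_g
\end{equation}
is an isomorphism.

The degree $0$ part of the left-hand side is the coordinate ring of the affine scheme $V\times_XU'$. Let $W_1,\ldots,W_q$ be the connected components of $f^{-1}(Y)$, and let $\widehat V_i$ be the completion of $V$ along $W_i$. Then
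$$\Gamma_*(\hX,\cG)=\prod_{i=1}^q\bigoplus_{m\geq0}H^0(\widehat V_i,f^*\cO_X(m)).$$
By Lemma \ref{domain}, each factor is a domain, and $g$ is nonzero in it because $f(V)$ meets $U$. So the degree $0$ part of the right-hand side of \eqref{rings} is a product of $q$ domains. Thus $V\times_XU'$ has exactly $q$ connected components.
\end{proof}

Passing to the normalization and using Proposition \ref{degreeone}, we obtain the following form of Theorem \ref{FH}.

\begin{coro}\label{morphisms}
Assume that $2a\geq n$. Let $f:V\to X$ be a morphism from a projective variety such that $f(V)$ meets $U$ and $\dim f(V)+a>n$. Then $f^{-1}(Y)$ is connected.
\end{coro}

\subsection{Examples}

We first show that the assumption $2a\geq n$ in Corollaries \ref{connected} and \ref{morphisms} is optimal. The construction is a variant of Hartshorne's example.

Let $1\leq a<n/2$. Let $X'=E\times T$, where $E$ is an elliptic curve and $T$ is a smooth projective variety of dimension $n-1$. Let $\tau$ be the involution of $X'$ given by translation by a point $\epsilon\in E$ of order $2$, and put $X=X'/\tau$. Let $Y'\subset X'$ be the intersection of $n-a$ general members of a very ample linear system. Passing through both $y$ and $\tau(y)$ imposes $2(n-a)>n$ conditions on these members, so $Y'\cap\tau(Y')=\emptyset$. Thus $Y'$ maps isomorphically onto a subvariety $Y\subset X$ with ample normal bundle, whose inverse image in $X'$ is disconnected.

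Assume moreover that $a\geq2$, and let $Z\subset X$ be the image of $\{0\}\times T$. Then $N_Z$ is trivial and $\dim Z+a>n$. But $Y\cap Z$ is isomorphic to $Y'\cap(\{0,\epsilon\}\times T)$, which is disconnected. In particular, in Theorem \ref{main} one may replace ``ample'' by ``nef'' for the subvariety of smaller dimension, but not for the other one.

Finally, the condition that $f(V)$ meets $U$ cannot be dropped. Let $X$ be the blow-up of $\mathbb P^n$ at a point outside a hyperplane $Y$, with $n\geq3$. The exceptional divisor $V$ satisfies $\dim V+\dim Y>n$, and it does not meet $Y$.

\end{document}
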